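# A counterexample to the circuit diameter conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Borgwardt, Finhold and Hemmecke conjectured that every $d$-dimensional polyhedron with $f$ facets has circuit diameter at most $f-d$. We disprove this by constructing a simple rational polytope of dimension 39, with 78 facets, whose circuit diameter is at least 40. The violation grows linearly with the dimension, and it occurs on a nonempty open set of inequality systems. The main tool is a circuit version of the basis-split count that Borgwardt, Grewe and Lee used for parallel and series connections. The proof needs no computer calculation.

## 1. Introduction

Let $P=\{z\in\mathbb R^d:Gz\le h\}$ be a pointed full-dimensional polyhedron with an irredundant description. A *circuit* is a vector $g\ne0$ such that $Gg$ has minimal support among the vectors $Gg'$ with $g'\neq0$. Equivalently, the rows of $G$ that vanish on $g$ have rank $d-1$. There are finitely many circuits up to scaling, and they include all edge directions.

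A *circuit walk* is a sequence of points of $P$ in which each step follows a circuit as far as feasibility allows. The *circuit distance* from a vertex $u$ to a vertex $v$ is the least number of steps in such a walk from $u$ to $v$. The *circuit diameter* is the largest circuit distance.

**Circuit diameter conjecture** [3]. *A $d$-dimensional polyhedron with $f$ facets has circuit diameter at most $f-d$.*

This is the circuit analogue of the Hirsch conjecture. It is called the main open problem of the area in [1], and is stated as open in the 2026 paper [10].

### Previous results

The Hirsch bound for edge walks was disproved by Klee and Walkup [8] for unbounded polyhedra, and by Santos [11] for polytopes. Matschke, Santos and Weibel [9] found smaller examples. A superpolynomial lower bound for edge walks has recently been announced by OpenAI (see the account in [6]). These results do not bound circuit diameters from below, because circuit walks have many more directions available.

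The results on the circuit conjecture itself have been positive.

- The bound $f-d$ holds if steps need not be maximal (Borgwardt, De Loera and Finhold [2]).
- It holds for the Klee–Walkup polyhedron (Stephen and Yusun [12]), and whenever $(f,d)=(8,4)$ (Borgwardt, Stephen and Yusun [5]).
- Black, Borgwardt and Brugger [1] showed that the apices of the spindles in [9, 11] are at circuit distance at most the dimension. This includes the explicit non-Hirsch polytopes of dimensions 20 and 23. They asked whether any $d$-dimensional spindle requires more than $d$ steps. (A *spindle* is a polytope with two vertices, its apices, such that each facet contains exactly one of them.)
- The best general upper bound is Natura's $O(m^2\log m)$, where $m=f-d$ [10]. It followed a bound of Dadush, Koh, Natura and Végh [7] that depends on a condition number.

### New results

For a $d\times d$ matrix $M$ and $b\in\mathbb R^d$, put
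$$P(M,b)=\{z\in\mathbb R^d: z\ge0,\ Mz\le b\}.$$
Call $(M,b)$ *admissible* if $M$ is nonnegative and invertible and $v=M^{-1}b$ is strictly positive. Then $b>0$ and $P(M,b)$ is bounded. The points $0$ and $v$ are nondegenerate vertices with complementary sets of tight inequalities. Hence all $2d$ inequalities define distinct facets, and $P(M,b)$ is a $d$-dimensional spindle.

**Theorem 1.** *There is a rational admissible pair $(M,b)$ with $d=39$ such that $P(M,b)$ is simple and the circuit distance from $0$ to $M^{-1}b$ is at least $40$. Hence the circuit diameter conjecture is false, even for simple polytopes.*

**Corollary 2.** *For every $d\ge1$ there is a simple $d$-polytope with $2d$ facets and circuit diameter at least $d+\lfloor d/39\rfloor$.*

Circuit distances depend on the realization and can change under arbitrarily small perturbations. Our counterexample can be made stable.

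**Theorem 3.** *There is a nonempty open set of admissible pairs $(M,b)\in\mathbb R^{39\times39}\times\mathbb R^{39}$ for which the circuit distance from $0$ to $M^{-1}b$ is at least $40$.*

Theorem 1 answers the spindle question of [1]. It refutes the circuit $d$-step and circuit non-revisiting conjectures of [5], since each is shown there to imply the circuit diameter conjecture. It also refutes the monotone version stated in [1]: take any objective uniquely optimized at $M^{-1}b$.

### Method

Borgwardt, Grewe and Lee [4] study polyhedra formed by linking two blocks in a parallel or series connection. Their key observation is that each block needs a fixed number of basic variables, so the link leaves very few to distribute. They use this *basis split* to construct short edge walks. We use the same count as an obstruction: a circuit that preserves $k$ linking constraints can spend only $k+1$ degrees of freedom among the blocks (Section 3).

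As in [9, 11], we first find an obstruction in low dimension (Section 4) and then pass to a polytope with $f=2d$ (Section 5). Our obstruction is inspired by their arrangement of two mutually incompatible ends of a path. Their passage to $f=2d$ uses wedges, under which circuit walks do not project to circuit walks [5]. We use instead a product of simplices cut by nearly parallel linking constraints.

## 2. Short circuit walks do not leave facets

Let $(M,b)$ be admissible. An *$\ell$-chain* in $P(M,b)$ consists of points $0=z^0,z^1,\dots,z^\ell\in P(M,b)$ and distinct rows $k_1,\dots,k_\ell$ of $Mz\le b$ such that

- each $z^j-z^{j-1}$ is zero or a circuit;
- row $k_i$ is tight at $z^j$ whenever $j\ge i$.

Steps of a chain need not be maximal. The next lemma uses a generic right-hand side, in the spirit of [5].

**Lemma 4.** *Let $(M,b)$ be admissible, and suppose that $P(M,b)$ has no $\ell$-chain for some $\ell\le d$. Then there are rational $b'$ arbitrarily close to $b$ such that $(M,b')$ is admissible, $P(M,b')$ is simple, and the circuit distance from $0$ to $M^{-1}b'$ exceeds $d$.*

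*Proof.* For $b'$ near $b$, the pair $(M,b')$ is admissible and $P(M,b')$ has no $\ell$-chain. Indeed, these polytopes are uniformly bounded and have the same finitely many circuit lines. So $\ell$-chains for a sequence $b'\to b$ would have a subsequence converging to an $\ell$-chain for $b$.

We now exclude finitely many proper linear subspaces of right-hand sides $b'$. Normalize circuits to unit length.

1. Exclude the span of any $d-1$ columns of $[M\ I]$. This makes $P(M,b')$ simple.
2. Exclude $ME$ for each proper subspace $E$ spanned by circuits.
3. For each ordered basis $g_1,\dots,g_d$ of circuits, write $M^{-1}b'=\sum_i\alpha_ig_i$. The map $b'\mapsto\alpha$ is a linear isomorphism. For all $j,k$, exclude the solution set of each of the equations
$$\sum_{i\le j}\alpha_i(g_i)_k=0,\qquad \sum_{i>j}\alpha_i(Mg_i)_k=0$$
whose coefficients are not all zero.

Choose a rational $b'$ near $b$ that is not excluded. Suppose that $z^0,z^1,\dots$ is a circuit walk from $0$ to $v=M^{-1}b'$ with at most $d$ steps $\alpha_jg_j$, where $\alpha_j>0$. By exclusion 2, it has exactly $d$ steps and the $g_j$ form a basis.

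Step $j$ is maximal, so some slack strictly decreases along $g_j$ and vanishes at $z^j=\sum_{i\le j}\alpha_ig_i$. By exclusion 3, this slack is not a coordinate $z_k$. It therefore belongs to a row $k_j$ of $M$, and
$$(Mg_j)_{k_j}>0,\qquad \sum_{i>j}\alpha_i(Mg_i)_{k_j}=(M(v-z^j))_{k_j}=0.$$
By exclusion 3 again, $(Mg_i)_{k_j}=0$ for all $i>j$. So row $k_j$ stays tight, and the rows $k_j$ are distinct. The first $\ell$ steps form an $\ell$-chain, a contradiction. ∎

## 3. The basis-split count for circuits

For a vector $y$ with coordinate sum zero, define its *degrees of freedom* by
$$\operatorname{dof}(y)=\max\{|\operatorname{supp}y|-1,\,0\}.$$
This is the dimension of the space of zero-sum vectors supported in $\operatorname{supp}y$.

Suppose that the coordinates of $\mathbb R^d$ are partitioned into blocks, and that $Mz\le b$ contains the *block row* $\sum_{l\in B}z_l\le1$ for each block $B$. Call the other rows of $M$ *linking rows*. For $g\in\mathbb R^d$, let
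$$\hat g_B=\Big(g_B,\,-\sum_{l\in B}g_l\Big).$$
This records the changes in block $B$ and in the slack of its block row.

**Lemma 5.** *If $g$ is a circuit and $K$ is the set of linking rows vanishing on $g$, then*
$$\sum_B\operatorname{dof}(\hat g_B)\le|K|+1.$$

*Proof.* The vectors $h$ with $\operatorname{supp}\hat h_B\subseteq\operatorname{supp}\hat g_B$ for all $B$ form a space of dimension $\sum_B\operatorname{dof}(\hat g_B)$. Impose the $|K|$ equations $(Mh)_k=0$ for $k\in K$. Every solution is annihilated by all the constraint rows that annihilate $g$. Since $g$ is a circuit, the solutions form a line. ∎

## 4. An obstruction in dimension six

### 4.1 A projected product of simplices

Let $S_n=\{y\in\mathbb R^n_{\ge0}:\sum_l y_l=1\}$, and let
$$U=S_3\times S_2\times S_3,$$
with points $\xi=(p,q,r)$. It has dimension 5 and has 18 vertices. Let $\xi^*$ be its barycenter. We write $\Delta$ for the change of a quantity between two points, and put
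$$\operatorname{dof}(\Delta\xi)=\operatorname{dof}(\Delta p)+\operatorname{dof}(\Delta q)+\operatorname{dof}(\Delta r).$$

Define an affine map to the plane by
$$x(\xi)=10^4\binom{3p_1-1}{3p_2-1}+100\Big(q_1-\frac12\Big)\binom12+\Big(r_1-\frac13\Big)\binom21-\Big(r_2-\frac13\Big)\binom31 .$$
Then $x(\xi^*)=0$, so the images of the 18 vertices sum to zero.

**Lemma 6.**

(a) *The vertex images are nonzero and pairwise nonparallel. Each edge of $U$ maps to a nondegenerate segment that is parallel to none of them.*

(b) *There is a constant $c$ such that $\|\Delta\xi\|\le c\|\Delta x\|$ whenever $\operatorname{dof}(\Delta\xi)\le2$.*

(c) *If two points of $U$ satisfy $\operatorname{dof}(\Delta p)\le1$, then there is a linear form $n\in\{x_1,x_2,x_1+x_2\}$ with*
$$n(\Delta x)=\gamma\,\Delta q_1+\rho,\qquad 100\le\gamma\le300,\quad|\rho|\le7.$$
*Each of these three forms has absolute value at least $9000$ at every vertex image.*

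*Proof.* The seven edge directions of $U$ map to nonzero multiples of
$$(1,0),\ (0,1),\ (1,-1);\qquad(1,2);\qquad(2,1),\ (3,1),\ (5,2),$$
for $p$, $q$ and $r$ respectively. The slopes $0,\infty,-1,2,\frac12,\frac13,\frac25$ are distinct. So the linear part of $x$ is injective on the span of any two edge directions. Every $\Delta\xi$ with $\operatorname{dof}(\Delta\xi)\le2$ lies in such a span, which proves (b).

Each vertex image differs by at most 110 in each coordinate from one of
$$10^4(2,-1),\qquad10^4(-1,2),\qquad10^4(-1,-1),$$
according to the value of $p$. Its slope is therefore within $0.05$ of $-\frac12$, $-2$ or $1$. These three intervals are disjoint and avoid the seven edge slopes. The images of two vertices with the same $p$ differ by a nonzero vector whose slope is $\frac12$, $\frac13$, $\frac25$, or lies in $[1.8,2.2]$. So these two images are not parallel. This proves (a).

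If $\operatorname{dof}(\Delta p)\le1$, then one of the three forms annihilates the contribution of $\Delta p$ to $\Delta x$. The forms take the values $100,200,300$ on $100(1,2)$. They vary by at most $5,2,7$ on the image of the $r$-triangle. Finally, their absolute values at vertex images are at least $10^4-220$. This proves (c). ∎

### 4.2 Thirty-six inequalities

Number the vertices $u^1,\dots,u^{18}$ so that their images $x^i=x(u^i)$ occur counterclockwise around the origin. Indices are taken modulo 18. Define linear forms on the plane by
$$a_1=0,\qquad a_{i+1}(x)=a_i(x)+\det(x^i,x).$$
This is consistent because $\sum_ix^i=0$.

Viewed as vectors, the differences $a_{i+1}-a_i$ are the $x^i$ rotated by $90^\circ$. They have distinct directions, are in counterclockwise order, and sum to zero. Thus $a_1,\dots,a_{18}$ are the vertices of a convex 18-gon $\Pi$, and $x^i$ is an outer normal of the edge $[a_i,a_{i+1}]$. That is,
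$$a_i(x^i)=a_{i+1}(x^i)>a_j(x^i)\qquad(j\ne i,i+1).\tag{1}$$

Put
$$\lambda_i(x)=\frac{\langle x^i,x\rangle}{\langle x^i,x^i\rangle},\qquad \beta_i(\xi)=q_j+r_k-\frac56,$$
where $q_j$ and $r_k$ are the coordinates of $q$ and $r$ that equal 1 at $u^i$. Then $\beta_i(\xi^*)=0$ and $\beta_i(u^i)=7/6$.

For a parameter $\eta>0$, and with $x=x(\xi)$, define 36 *slacks* on $U\times\mathbb R$:
$$A_i=t-a_i(x),\qquad C_i=t-\frac{a_i(x)+a_{i+1}(x)}2-\eta\lambda_i(x)+\eta^2\beta_i(\xi).$$
Let
$$Q=\{(\xi,t)\in U\times\mathbb R: A_i\ge0\text{ and }C_i\ge0\text{ for all }i\}.$$

For a move between two points of $Q$, let $K$ be the set of those slacks, among these 36, that have the same value at both points. Call the move *sparse* if
$$\operatorname{dof}(\Delta\xi)\le|K|.$$

**Proposition 7.** *For all sufficiently small $\eta>0$, there are no points $y^1,\dots,y^4\in Q$ and distinct slacks $T_1,\dots,T_4$ such that*

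- *$y^1$ lies over a vertex of $U$;*
- *the three moves $y^j\to y^{j+1}$ are sparse;*
- *$T_l(y^j)=0$ whenever $j\ge l$.*

The idea is that each vertex $u^i$ lies under its own thin facet $C_i=0$. To make two more slacks vanish, one must travel to the tip of this facet, and this spends all available freedom on $p$. A fourth slack can then vanish only if $\beta_i$ drops almost to zero. That requires large changes in both $q$ and $r$, which costs one degree of freedom too many.

*Proof.* Suppose that such points exist, with $y^1$ over $u^i$. Constants in $O(\cdot)$ depend only on the fixed data above, and not on $\eta$ or the points. Note that $\xi$ and $x$ are bounded.

**Local coordinates.** Write $C=C_i$, $A=A_i$, $A'=A_{i+1}$, $\lambda=\lambda_i$ and $\beta=\beta_i$. Call the other 33 slacks *far*. Put
$$D=\tfrac12\det(x^i,x),\qquad\varphi=\lambda-\eta\beta.$$
The pair $(\lambda,D)$ is a linear coordinate system on the plane, in which $x^i=(1,0)$. By definition,
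$$A-C=\eta\varphi+D,\qquad A'-C=\eta\varphi-D.\tag{2}$$
For each far slack $F$,
$$F-C=\mu_F\lambda+\nu_FD+O(\eta^2),\tag{3}$$
where the coefficients $\mu_F,\nu_F$ are affine functions of $\eta$. By (1), $\mu_F>0$ at $\eta=0$. So there is a constant $\mu>0$ with $\mu_F\ge\mu$ for all far $F$ and all small $\eta$.

At $y^1$ we have $\lambda=1$ and $D=0$, so every other slack exceeds $C$ by at least $\eta/2$. Hence $T_1=C$, and $C=0$ at all four points. At these points, (2) gives
$$A+A'=2\eta\varphi\ge0,\qquad|D|\le\eta\varphi=O(\eta).\tag{4}$$
In particular $|D|\le\eta\lambda+O(\eta^2)$. Substituting in (3), we obtain, at each of the four points,
$$\lambda\ge\eta/20\quad\Longrightarrow\quad F\ge\mu\lambda/2>0\ \text{ for every far }F.\tag{5}$$

The following two claims apply to each of the three moves. In each move, $C\in K$.

**Claim 1.** *If $K$ contains a far slack and $|K|\ge3$, then every slack changes by $O(\eta^2)$.*

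Let $C,F,G\in K$ be distinct, with $F$ far. At $\eta=0$ these slacks are $t-m(x)$, $t-f(x)$ and $t-g(x)$, for three distinct boundary points $m,f,g$ of $\Pi$. Here $m$ is the midpoint of $[a_i,a_{i+1}]$, and $f$ is not on that edge. The line through $m$ and $f$ meets the boundary of $\Pi$ only in those two points. Hence $m-f$ and $m-g$ are linearly independent.

The equations $\Delta(F-C)=\Delta(G-C)=0$ have the form $N_\eta\,\Delta x=O(\eta^2)$. As $\eta\to0$, the matrix $N_\eta$ tends to the invertible matrix with rows $m-f$ and $m-g$. Thus $\Delta x=O(\eta^2)$, and the claim follows from (2) and (3).

**Claim 2.** *If $|K|\le2$ and $|\Delta\lambda|\ge1/4$, then $\Delta q=0$ and $\Delta r=0$.*

By (4), $\Delta x=(\Delta\lambda)x^i+O(\eta)$. If $\operatorname{dof}(\Delta p)\le1$, then Lemma 6(c) gives
$$2250-O(\eta)\le|n(\Delta x)|\le307,$$
which is false. So $\operatorname{dof}(\Delta p)=2$, and sparsity proves the claim.

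**First move.** We show that
$$\lambda(y^2)\ge1/3,\qquad\beta(y^2)=7/6+O(\eta).\tag{6}$$
The slack $T_2$ falls from at least $\eta/2$ to $0$. So $T_2\notin K$, and the hypothesis of Claim 1 fails. Three cases remain.

*Case 1: $K=\{C\}$.* Then $\Delta\xi$ is a multiple of an edge direction. By Lemma 6(a), $D$ is nonconstant along every edge. Since $\Delta D=O(\eta)$, we get $\Delta\xi=O(\eta)$, and (6) follows.

*Case 2: $K=\{C,F\}$ with $F$ far.* By (3) and (4), both $\Delta D$ and $\Delta\lambda$ are $O(\eta)$. Lemma 6(b) gives $\Delta\xi=O(\eta)$, and (6) follows.

*Case 3: $K\subseteq\{C,A,A'\}$ and $K$ contains $A$ or $A'$.* By symmetry, say $A\in K$. At $y^2$,
$$2\eta\varphi=A+A'=\eta(1-7\eta/6)+A'.$$
Hence $\lambda(y^2)\ge1/2-O(\eta)$, and by (5) no far slack vanishes there. So $T_2=A'$. It follows that $K=\{C,A\}$ and $\lambda(y^2)=1/2+O(\eta)$. By Claim 2, $q$ and $r$ are unchanged, and (6) follows.

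By (5) and (6), $T_2\in\{A,A'\}$. After exchanging the names $A,A'$ and the sign of $D$ if necessary, we may assume that $T_2=A$.

**Second move.** At $y^2$ we have $A'=2\eta\varphi\ge\eta/2$, and every far slack is at least $\mu/6$. So $T_3$ falls by at least $\eta/2$. Since $C,A\in K$, Claim 1 shows that $K$ contains no far slack.

At $y^3$, either $A'=0$, in which case $\lambda=\eta\beta$, or a far slack vanishes, in which case $\lambda<\eta/20$ by (5). In both cases $\lambda$ and $\varphi$ have fallen by at least $1/4$. Thus $A'=2\eta\varphi$ changes, and $K=\{C,A\}$. By Claim 2, $q$ and $r$ are unchanged, so
$$\beta(y^3)=7/6+O(\eta).\tag{7}$$
Since $\varphi\ge0$, we get $\lambda(y^3)\ge\eta$. By (5), every far slack at $y^3$ is at least $\mu\eta/2$. Hence $T_3=A'$.

**Third move.** Now $T_4$ is far, and it falls by at least $\mu\eta/2$. By Claim 1, $K=\{C,A,A'\}$, so $\operatorname{dof}(\Delta\xi)\le3$. At both $y^3$ and $y^4$, (2) gives
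$$D=0,\qquad\lambda=\eta\beta.$$
In particular $\Delta x=O(\eta)$.

If $\operatorname{dof}(\Delta p)=2$, then at least one of $q,r$ is unchanged. If $\operatorname{dof}(\Delta p)\le1$, then Lemma 6(c) gives $|\Delta q_1|=|\Delta q_2|\le0.07+O(\eta)$.

Recall that $\beta=q_j+r_k-5/6$. By (7), both $q_j$ and $r_k$ equal $1-O(\eta)$ at $y^3$. So in either case one of them is at least $0.93-O(\eta)$ at $y^4$, and the other is nonnegative. Therefore
$$\beta(y^4)\ge0.93-\tfrac56-O(\eta)>\tfrac1{20}.$$
Then $\lambda(y^4)>\eta/20$, and (5) gives $T_4(y^4)>0$. This is a contradiction. ∎

## 5. The polytope of dimension 39

Fix a rational $\eta>0$ for which Proposition 7 holds. From now on, constants in $O(\cdot)$ may depend on $\eta$.

Write the 36 slacks as $t-H_k(\xi)$ for $k=0,\dots,35$. The formulas of Section 4 define the $H_k$ as rational affine functions on all of $\mathbb R^8$, and they vanish at $\xi^*$.

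On the affine hull of $U$, the differences of the $H_k$ span the five-dimensional space of affine functions vanishing at $\xi^*$. Indeed, differences of the $a_i$ give both coordinates of $x$. The remaining differences then give every $\beta_i$. Differences of the $\beta_i$ give $q_1-q_2$, $r_1-r_3$ and $r_2-r_3$. These three functions and $x$ together determine $\xi$. We may therefore choose the numbering so that
$$H_1-H_0,\ \dots,\ H_5-H_0\ \text{ have }\xi^*\text{ as their only common zero in }\operatorname{aff}U.\tag{8}$$

Add a fourth block $s\in\mathbb R^{31}$, and let
$$z=(p,q,r,s)\in\mathbb R^{3+2+3+31}=\mathbb R^{39},\qquad\xi=(p,q,r).$$
For each of the four blocks $B$, put $w_B=1-\sum_{l\in B}z_l$, and let $W=\sum_Bw_B$. Put
$$\sigma_k=0\quad(0\le k\le5),\qquad\sigma_k=s_{k-5}-\tfrac1{31}\quad(6\le k\le35).$$
For $\varepsilon>0$, define $P_\varepsilon$ by the following 78 inequalities:
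$$
\begin{aligned}
z&\ge0,\\
w_B&\ge0&&\text{for each of the four blocks},\\
W-\varepsilon\big(H_k(\xi)-H_0(\xi)\big)-\varepsilon^2\sigma_k&\ge0&&\text{for }k=1,\dots,35.
\end{aligned}
$$
Thus $P_\varepsilon=P(M_\varepsilon,b_\varepsilon)$, where $M_\varepsilon$ has four block rows and 35 linking rows.

**Lemma 8.** *For small $\varepsilon>0$, the pair $(M_\varepsilon,b_\varepsilon)$ is admissible.*

*Proof.* Every entry of a linking row is $1+O(\varepsilon)$, so $M_\varepsilon\ge0$. Consider the system $M_\varepsilon z=b_\varepsilon$. The block rows say that every block sums to 1. By (8), the first five linking rows then say that $\xi=\xi^*$. The other thirty say that $s_1=\dots=s_{30}=1/31$, and so $s_{31}=1/31$. The square system thus has a unique solution, and it is strictly positive. ∎

**Proposition 9.** *For all sufficiently small $\varepsilon>0$, the polytope $P_\varepsilon$ has no $7$-chain.*

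*Proof.* Suppose that $7$-chains $z^0,\dots,z^7$, with rows $k_1,\dots,k_7$, exist for a sequence $\varepsilon\to0$. Since $P_\varepsilon\subseteq[0,1]^{39}$, every linking slack equals $W+O(\varepsilon)$ on $P_\varepsilon$.

**The first four steps.** We show by induction that the following holds for $j=0,\dots,3$: exactly $j$ blocks of $z^j$ are standard unit vectors, the other blocks are zero, and $k_1,\dots,k_j$ are the block rows of the unit blocks. This is clear for $j=0$.

Assume the statement for some $j\le3$, so that $W(z^j)=4-j$. If $k_{j+1}$ is a block row, then $W(z^{j+1})\le3-j$. If it is a linking row, then $W(z^{j+1})=O(\varepsilon)$. In either case $W$ falls by at least $1-O(\varepsilon)$, so every linking slack changes.

Apply Lemma 5, with $K=\emptyset$, to $g=z^{j+1}-z^j$. Only one block $B$ moves, and $\hat g_B$ has exactly two nonzero entries. One of them is $\Delta w_B$, because $W$ changes. The rows $k_1,\dots,k_j$ stay tight, so $B$ was a zero block. The step therefore raises a single coordinate of $B$ from $0$ to $1-w_B(z^{j+1})$.

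If $j\le2$, another zero block remains. Then $W(z^{j+1})\ge1$ and no linking row is tight. So $k_{j+1}$ is the block row of $B$, which completes the induction. If $j=3$, then $w_B(z^4)=W(z^4)=O(\varepsilon)$. Hence
$$z^4\text{ is within }O(\varepsilon)\text{ of a vertex of }U\times S_{31}.\tag{9}$$

**Passing to the limit.** Let $B^*$ be the block moved in the fourth step. At $z^4,\dots,z^7$ the other three block rows are tight, so $W=w_{B^*}$. Give the block row of $B^*$ the index $0$. Then $k_4,\dots,k_7$ are distinct elements of $\{0,\dots,35\}$.

At these four points, define
$$t=W/\varepsilon+H_0(\xi).$$
For every $k=0,\dots,35$, the slack of row $k$ divided by $\varepsilon$ is
$$t-H_k(\xi)-\varepsilon\sigma_k.\tag{10}$$
Row $k_4$ is tight at all four points. So $t$ is bounded there, and $W=O(\varepsilon)$.

Pass to a subsequence along which the points and their values of $t$ converge. We may also assume that $B^*$, the rows $k_j$, and the set of inequalities whose slack changes in each step are constant. Let $y^j$ be the limit of $(\xi,t)$ at $z^{j+3}$, for $j=1,\dots,4$.

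By (10) and $W\to0$, these points lie in $Q$. By (9), $y^1$ lies over a vertex of $U$. The four distinct slacks $T_l=t-H_{k_{l+3}}$ satisfy $T_l(y^j)=0$ for $j\ge l$.

**The limiting moves are sparse.** Consider a step $g=z^{j+1}-z^j$ with $4\le j\le6$, and let $\bar g$ be its limit. If $\bar g=0$, the move is sparse. Otherwise we may assume that $g$ is a circuit. Let $K_0$ be the set of linking rows vanishing on $g$. By (10), the corresponding slacks belong to the set $K$ of the limiting move.

Each block $\bar g_B$ has sum zero, and supports cannot grow in the limit. So $\operatorname{dof}(\bar g_B)\le\operatorname{dof}(\hat g_B)$ for every $B$. There are two cases.

- If $\Delta W=0$, then the slack $t-H_0$ also belongs to $K$. Lemma 5 gives
$$\sum_B\operatorname{dof}(\bar g_B)\le|K_0|+1\le|K|.$$
- If $\Delta W\ne0$, then $\hat g_{B^*}$ has at least two nonzero entries. One of them is its last entry, which is not a coordinate of $\bar g_{B^*}$. Hence $\operatorname{dof}(\bar g_{B^*})\le\operatorname{dof}(\hat g_{B^*})-1$, and Lemma 5 gives
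$$\sum_B\operatorname{dof}(\bar g_B)\le|K_0|\le|K|.$$

Dropping the term of the block $s$ gives $\operatorname{dof}(\Delta\xi)\le|K|$ in both cases. The points $y^1,\dots,y^4$ therefore contradict Proposition 7. ∎

**Proof of Theorem 1.** Fix a small rational $\varepsilon>0$. By Lemma 8 and Proposition 9, $(M_\varepsilon,b_\varepsilon)$ is a rational admissible pair with no $7$-chain. Apply Lemma 4. ∎

## 6. Linear excess and stability

**Proof of Corollary 2.** Let $P$ be the polytope of Theorem 1, and let $k=\lfloor d/39\rfloor$. The product $P^k\times[0,1]^{d-39k}$ is simple, has dimension $d$, and has $2d$ facets.

By support minimality, a circuit of a product is a circuit of a single factor. A step along it is maximal in the product exactly when it is maximal in that factor. Circuit distances therefore add, and the circuit diameter is at least $40k+(d-39k)=d+k$. ∎

**Proof of Theorem 3.** Let $d=39$, and start with an admissible pair $(M,b)$ that has no $7$-chain. The circuits are the nonzero vectors annihilated by $d-1$ independent rows of $\binom IM$.

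*Step 1: changing one entry.* Let $M^\theta$ be obtained by adding $\theta>0$ to the entry $(k,l)$ of $M$. For small $\theta$, the pair $(M^\theta,b)$ is admissible. We show that it has no $7$-chain. By the compactness argument in Lemma 4, it suffices to show that any limit $g$ of unit circuits $g^\theta$ for $M^\theta$, as $\theta\to0$, is a circuit for $M$.

Pass to a subsequence on which $g^\theta$ is annihilated by $d-1$ independent rows with a fixed index set $Z$. If these rows are still independent at $\theta=0$, we are done. Otherwise $Z$ contains the perturbed row $M_k+\theta e_l^{\mathsf T}$, and $M_k$ lies in the span of the other $d-2$ rows of $Z$. Replacing the perturbed row by $e_l^{\mathsf T}$ then leaves the span unchanged. This gives $d-1$ independent rows of $\binom IM$ that annihilate every $g^\theta$, and hence $g$.

*Step 2: general position.* Suppose that some square minor of $M$ vanishes, and take one of smallest size. Its cofactors are nonzero, where the empty minor counts as 1. A small increase in one of its entries makes this minor nonzero and keeps all nonzero minors nonzero. After finitely many applications of Step 1, all minors of $M$ are nonzero and there is still no $7$-chain.

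Now $M>0$, and any $d$ rows of $\binom IM$ are independent. By Lemma 4, we may change $b$ so that the circuit distance from $0$ to $M^{-1}b$ exceeds $d$.

*Step 3: openness.* All pairs near $(M,b)$ are admissible, and their polytopes are uniformly bounded. Suppose that a sequence of pairs converging to $(M,b)$ admits circuit walks of length at most $d$ from $0$ to the opposite apex. Pass to a subsequence on which the length is fixed and the points and unit directions converge. For each step, also fix the $d-1$ rows that define its circuit and an inequality that stops it.

Each limiting direction is a circuit for $M$. The row of its stopping inequality is not among the $d-1$ defining rows. Since any $d$ rows are independent, this row does not vanish on the limiting direction. So each limiting step is either zero or maximal. Deleting the zero steps gives a circuit walk from $0$ to $M^{-1}b$ of length at most $d$, a contradiction. ∎

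**Remarks.** The obstruction is one-directional. From $M^{-1}b$ one reaches $0$ in 39 circuit steps, by lowering the coordinates to zero one at a time. We have not tried to minimize the dimension or to give numerical values for $\eta$, $\varepsilon$ and the perturbation of $b$. In terms of $m=f-d$, the largest circuit diameter now lies between $m+\lfloor m/39\rfloor$ and Natura's $O(m^2\log m)$. We do not determine whether it is $O(m)$.
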